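\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Iso}{\operatorname{Isom}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\lvert#1\rvert}

\title{Making conical bicombings consistent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{conical bicombing, consistent convex bicombing, injective metric space}
\subjclass[2020]{Primary 53C23; Secondary 20F65 and 51F99}

\begin{document}

\begin{abstract}
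We settle the question of Descombes and Lang whether a conical bicombing can be improved to a consistent convex one. For proper metric spaces the answer is positive, and the new bicombing retains all symmetries of the given one. The answer is also positive for all injective metric spaces, with no assumption on compactness or dimension. In general it is negative: we construct a complete metric space with a conical bicombing but no convex bicombing, and one with a convex bicombing but no consistent convex bicombing. As an application, we show that every hierarchically hyperbolic group acts metrically properly and coboundedly on a complete metric space with an equivariant consistent convex bicombing.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Improving bicombings on proper spaces}

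A \textit{bicombing} on a metric space \(X\) is a map \(\sigma\colon X\times X\times[0,1]\to X\) such that each \(\sigma_{xy}\coloneqq\sigma(x,y,\cdot)\) is a geodesic from \(x\) to \(y\). Throughout, geodesics have constant speed and are defined on \([0,1]\). One calls \(\sigma\) \textit{conical} if
\begin{equation}\label{eq:conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\leq(1-t)\,d(x,x')+t\,d(y,y')
\end{equation}
for all \(x,y,x',y'\in X\) and \(t\in[0,1]\), and \textit{convex} if the left-hand side of \eqref{eq:conical} is always a convex function of \(t\). It is \textit{reversible} if \(\sigma_{xy}(t)=\sigma_{yx}(1-t)\) for all \(x,y,t\), and \textit{consistent} if
\[
\sigma\bigl(\sigma_{xy}(a),\sigma_{xy}(b),\lambda\bigr)=\sigma_{xy}\bigl((1-\lambda)a+\lambda b\bigr)
\]
whenever \(0\leq a\leq b\leq1\) and \(\lambda\in[0,1]\). (As in \cite{DL}, and unlike in \cite{Basso}, we do not include reversibility in the definition of consistency.) A set \(C\subset X\) is \textit{\(\sigma\)-convex} if it contains \(\sigma_{xy}\) for all \(x,y\in C\). If \(G\) is a group acting on \(X\) by isometries, then \(\sigma\) is \textit{\(G\)-equivariant} if \(g\circ\sigma_{xy}=\sigma_{gx\,gy}\) for all \(g\in G\) and \(x,y\in X\).

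For any bicombing one has the implications
\[
\text{consistent and conical}\quad\Longrightarrow\quad\text{convex}\quad\Longrightarrow\quad\text{conical},
\]
and this gives three notions of non-positive curvature. The weakest is the easiest to verify, because it passes to \(1\)-Lipschitz retracts. The strongest is the one that most resembles the convexity of Busemann spaces. Descombes and Lang \cite{DL} asked whether the three notions define the same class of spaces; see also \cite[Question~1.2]{BM} for proper spaces and \cite[Question~7.1]{BKS}.

Several partial results are known. A proper metric space with a conical bicombing admits a convex bicombing \cite[Theorem~1.1]{DL}. On a space of finite combinatorial dimension a convex bicombing is automatically consistent, reversible and unique \cite[Theorem~1.2]{DL}, but in general it need not be consistent, even if the space is compact \cite[Theorem~1.1]{BM}. A geodesic \(\alpha\) is called \textit{straight} if \(t\mapsto d(z,\alpha(t))\) is convex for every \(z\in X\). The result closest to ours is due to Basso \cite[Theorem~1.4]{Basso}. He proved that a proper metric space with a conical bicombing carries a reversible consistent bicombing \(\gamma\) by straight geodesics such that \(t\mapsto d(\gamma_{xy}(t),\gamma_{x'y'}(t))\) is convex provided that \(d(x,y)=d(x',y')\). Our first theorem removes this restriction on the lengths.

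\begin{Thm}\label{thm:proper}
Let \(X\) be a proper metric space with a conical bicombing \(\sigma\). Then \(X\) admits a reversible consistent convex bicombing \(\gamma\) with the following properties:
\begin{enumerate}
\item every closed \(\sigma\)-convex subset of \(X\) is \(\gamma\)-convex;
\item if \(\sigma\) is \(G\)-equivariant, then so is \(\gamma\).
\end{enumerate}
\end{Thm}

Recall that \(X\) is \textit{injective} if \(1\)-Lipschitz maps into \(X\) extend, as \(1\)-Lipschitz maps, to every metric space containing their domain. An \(\Iso(X)\)-equivariant conical bicombing exists on every injective space \cite[Proposition~3.8]{Lang} and on every compact space with a conical bicombing \cite[Lemma~4.5]{Basso}. Hence, if the space \(X\) in Theorem~\ref{thm:proper} is injective or compact, then it has an \(\Iso(X)\)-equivariant reversible consistent convex bicombing.

As in \cite{Basso}, we obtain \(\gamma\) as an ultralimit of discrete geodesics which are fixed points of a midpoint averaging operator. In \cite{Basso} each point is the midpoint of its two neighbours. Two such chains can be compared only when both are traversed at the same number of steps per unit time, and this is why equal lengths are needed there. We average with many step sizes instead. The step sizes \(h\) range over a F{\o}lner set of the multiplicative group of positive rationals, and step size \(h\) is used at the times \(h^2,2h^2,3h^2,\dots\). In this way all step sizes contribute the same variance, and the schedule is almost invariant under any fixed rational change of scale. This allows us to compare geodesics at different speeds.

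Properness is used only to ensure that the limit lies in \(X\). In general we obtain a bicombing on the ultrapower \(X^\omega\) with respect to a free ultrafilter \(\omega\) on the positive integers (see Section~\ref{sec:ultra}).

\begin{Thm}\label{thm:ultra}
Let \(X\) be a complete metric space with a conical bicombing \(\sigma\). Then \(X^\omega\) admits a reversible consistent convex bicombing \(\gamma\) such that \(C^\omega\) is \(\gamma\)-convex for every closed \(\sigma\)-convex set \(C\subset X\), and \(\gamma\) is \(G\)-equivariant whenever \(\sigma\) is.
\end{Thm}

This has a consequence for groups. An isometric action of \(G\) on \(X\) is \textit{metrically proper} if \(\{g\in G: d(o,go)\leq r\}\) is finite for some \(o\in X\) and all \(r>0\). It is \textit{cobounded} if \(X\) lies in a bounded neighbourhood of an orbit.

\begin{Cor}\label{cor:groups}
If a group \(G\) acts metrically properly and coboundedly on an injective metric space, then it acts metrically properly and coboundedly on a complete metric space with a \(G\)-equivariant reversible consistent convex bicombing.
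\end{Cor}

By a theorem of Haettel, Hoda and Petyt \cite{HHP}, the hypothesis holds for all hierarchically hyperbolic groups, and in particular for mapping class groups of surfaces of finite type.

\subsection{Extending consistent bicombings}

For injective spaces we can dispense with properness, and we can even prescribe a part of the bicombing. We call two maps \(\alpha,\beta\colon[0,1]\to X\) \textit{compatible} if
\[
(s,t)\mapsto d(\alpha(s),\beta(t))
\]
is a convex function on the square \([0,1]^2\). The geodesics of a reversible consistent convex bicombing are straight and pairwise compatible (see Lemma~\ref{lem:family}). In an injective space there is no other constraint.

\begin{Thm}\label{thm:injective}
Every injective metric space \(X\) admits a reversible consistent convex bicombing. More precisely, if \(\Gamma\) is any family of pairwise compatible straight geodesics in \(X\), then there is such a bicombing \(\gamma\) with \(\gamma_{\alpha(0)\alpha(1)}=\alpha\) for all \(\alpha\in\Gamma\).
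\end{Thm}

The proof is independent of that of Theorem~\ref{thm:proper}. It combines a variant of Perron's method with the argument by minimal admissible sets and Chebyshev centres that is familiar from metric fixed point theory (see \cite{Baillon}, \cite{Sine}, \cite{Soardi}). The geodesics are chosen one at a time, and we do not know whether a non-proper injective space always has an \(\Iso(X)\)-equivariant consistent convex bicombing.

Basso showed that reversible conical bicombings extend from \(X\) to its injective hull \(E(X)\), and he deduced that the complete spaces with a conical bicombing are the closed \(\sigma\)-convex subsets of injective spaces, where \(\sigma\) ranges over conical bicombings \cite[Theorems~1.1 and~1.2]{Basso}. Theorem~\ref{thm:injective} yields the consistent versions of both results.

\begin{Cor}\label{cor:hull}
Every reversible consistent convex bicombing on a metric space \(X\) extends to a reversible consistent convex bicombing on \(E(X)\). Thus, \(X\) admits such a bicombing if and only if it is isometric to a \(\gamma\)-convex subset of an injective metric space with a reversible consistent convex bicombing \(\gamma\).
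\end{Cor}

\subsection{Bicombings that cannot be improved}

Our last result shows that for complete metric spaces the three notions of non-positive curvature are pairwise distinct.

\begin{Thm}\label{thm:counter}
There exist bounded, separable, complete metric spaces \(X_1\) and \(X_2\) such that the following holds.
\begin{enumerate}
\item \(X_1\) admits a reversible conical bicombing, but two of its points are not joined by any straight geodesic. In particular, \(X_1\) admits no convex bicombing.
\item \(X_2\) admits a reversible convex bicombing, but no consistent conical bicombing.
\end{enumerate}
\end{Thm}

Therefore, properness cannot be weakened to completeness in Theorem~\ref{thm:proper}, nor in \cite[Theorem~1.1]{DL} or \cite[Theorem~1.4]{Basso}, and in Theorem~\ref{thm:ultra} one cannot replace \(X^\omega\) by \(X\). Both examples are built from the space of iterated formal midpoints that Basso, Krifka and Soultanis \cite{BKS} introduced in order to exhibit a non-compact convex hull. We view a formal midpoint as a martingale and measure how much of its quadratic variation comes from large jumps.

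%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Compatible geodesics and midpoint maps}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Compatible geodesics}

Suppose that a map \(\alpha\colon[0,1]\to X\) is compatible with all constant maps. Then \(\alpha\) is a straight geodesic, as observed in \cite[Section~3]{DL}. Indeed, for \(0\leq s<t\leq1\) the convexity of \(d(\alpha(t),\alpha(\cdot))\) and \(d(\alpha(0),\alpha(\cdot))\) gives
\[
d(\alpha(s),\alpha(t))\leq\bigl(1-\tfrac{s}{t}\bigr)\,d(\alpha(0),\alpha(t))\leq(t-s)\,d(\alpha(0),\alpha(1)),
\]
and equality follows from the triangle inequality. Notice also that every geodesic is compatible with itself. By the next lemma, we never have to verify consistency directly.

\begin{Lem}\label{lem:family}
Let \(\Gamma\) be a family of pairwise compatible geodesics in \(X\) which contains, for all \(x,y\in X\), a geodesic \(\gamma_{xy}\) from \(x\) to \(y\). Then \(\gamma_{xy}\) is unique, and \(\gamma\) is a reversible consistent convex bicombing. Conversely, the geodesics of any such bicombing are straight and pairwise compatible.
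\end{Lem}

\begin{proof}
Let \(\alpha,\beta\in\Gamma\) and \(a,b\in[0,1]\) satisfy \(\beta(0)=\alpha(a)\) and \(\beta(1)=\alpha(b)\). The non-negative function \(\lambda\mapsto d(\alpha((1-\lambda)a+\lambda b),\beta(\lambda))\) is convex and vanishes at \(0\) and \(1\), so it vanishes identically. The cases \((a,b)=(0,1)\), \((a,b)=(1,0)\) and \(a\leq b\) give uniqueness, reversibility and consistency, respectively. Convexity follows by restricting to the diagonal of the square.

Conversely, if \(\gamma\) is reversible and consistent, then \(\lambda\mapsto\gamma_{xy}((1-\lambda)a+\lambda b)\) is a geodesic of \(\gamma\) for all \(a,b\in[0,1]\). Applied to two such geodesics, \eqref{eq:conical} is the inequality that defines compatibility. Since constant maps are geodesics of \(\gamma\), straightness follows as well.
\end{proof}

\subsection{Conical midpoint maps}

A \textit{conical midpoint map} on \(X\) is a map \(m\colon X\times X\to X\) such that \(m(x,x)=x\), \(m(x,y)=m(y,x)\) and
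\begin{equation}\label{eq:mid}
d(m(x,y),m(x',y'))\leq\tfrac12d(x,x')+\tfrac12d(y,y')
\end{equation}
for all \(x,y,x',y'\in X\). A set \(C\) is \textit{\(m\)-invariant} if \(m(C\times C)\subset C\).

If \(X\) is complete, then \(m\) \textit{induces} a reversible conical bicombing (see \cite[Section~5]{BKS}). One puts \(\sigma_{xy}(0)=x\), \(\sigma_{xy}(1)=y\) and
\[
\sigma_{xy}\bigl(\tfrac{2k+1}{2^{n+1}}\bigr)=m\Bigl(\sigma_{xy}\bigl(\tfrac{k}{2^n}\bigr),\sigma_{xy}\bigl(\tfrac{k+1}{2^n}\bigr)\Bigr),
\]
checks the required properties at dyadic times by induction on \(n\), and extends by continuity. Closed \(m\)-invariant sets are clearly convex for this bicombing. For the opposite direction we recall a construction from \cite[Section~3]{BM}.

\begin{Lem}\label{lem:mid}
Let \(\sigma\) be a conical bicombing on a complete metric space \(X\). Then there is a conical midpoint map \(m\) on \(X\) such that all closed \(\sigma\)-convex sets are \(m\)-invariant, and \(m\) is \(G\)-equivariant whenever \(\sigma\) is.
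\end{Lem}

\begin{proof}
Put \(x_0=x\), \(y_0=y\), \(x_{n+1}=\sigma(x_n,y_n,\tfrac12)\) and \(y_{n+1}=\sigma(y_n,x_n,\tfrac12)\). By \eqref{eq:conical},
\[
d(x_{n+1},y_{n+1})\leq\tfrac12d(x_n,y_{n+1})+\tfrac12d(y_n,y_{n+1})=\tfrac12d(x_n,y_n).
\]
As \(d(x_n,x_{n+1})=\frac12d(x_n,y_n)\), the two sequences have a common limit \(m(x,y)\), which is symmetric in \(x\) and \(y\). For a second pair \(x',y'\), induction shows that \(d(x_n,x_n')\) and \(d(y_n,y_n')\) are at most \(\frac12d(x,x')+\frac12d(y,y')\) for all \(n\geq1\). This gives \eqref{eq:mid}, and the remaining properties are clear from the construction.
\end{proof}

\subsection{Ultrapowers and injective hulls}\label{sec:ultra}

We fix a free ultrafilter \(\omega\) on the positive integers. The \textit{ultrapower} \(X^\omega\) consists of the classes \([x_n]\) of bounded sequences in \(X\), with the metric \(d([x_n],[y_n])=\lim_\omega d(x_n,y_n)\); sequences at distance zero are identified. It is a complete metric space (see \cite[Chapter~I.5]{BH}) which contains \(X\) as the set of constant sequences, and isometries of \(X\) act on it termwise. For \(C\subset X\) we regard \(C^\omega\) as a subset of \(X^\omega\). If \(X\) is proper and \(C\) is closed, then \(C^\omega=C\).

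Every metric space \(X\) is contained in its \textit{injective hull} \(E(X)\), which was constructed by Isbell \cite{Isbell}. We only need that \(E(X)\) is injective, and hence complete, and that
\begin{equation}\label{eq:extremal}
d(e,x)=\sup_{z\in X}\,\bigl[d(z,x)-d(z,e)\bigr]
\end{equation}
for all \(e\in E(X)\) and \(x\in X\); see \cite[Section~3]{Lang}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Averaging over many scales}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section \(X\) is a complete metric space with a conical midpoint map \(m\).

\subsection{Discrete geodesics as fixed points}

Let \(N\geq2\) and \(h\geq0\) be integers. For a map \(f\colon\{0,\dots,N\}\to X\) we define
\[
T_hf(i)\coloneqq m\bigl(f(i-h_i),f(i+h_i)\bigr),\qquad\text{where } h_i\coloneqq\min\{h,i,N-i\}.
\]
In particular, \(T_0\) is the identity. A \textit{word} is a finite sequence of positive numbers, and \(w^j\) denotes the concatenation of \(j\) copies of the word \(w\). If \(w=(a_1,\dots,a_r)\) has integer letters, we write \(T_w\coloneqq T_{a_1}\circ\dots\circ T_{a_r}\). Let \(\mathcal{G}_N(x,y)\) be the set of all \(f\colon\{0,\dots,N\}\to X\) with \(f(0)=x\), \(f(N)=y\) and
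\begin{equation}\label{eq:discrete}
d(f(i),f(j))\leq\frac{\abs{i-j}}{N}\,d(x,y)
\end{equation}
for all \(i,j\). By the triangle inequality, equality then holds in \eqref{eq:discrete}.

\begin{Lem}\label{lem:fixed}
Let \(w\) be a nonempty word with integer letters. Then \(T_w\) has a unique fixed point \(f^{w,N}_{xy}\) in \(\mathcal{G}_N(x,y)\). It takes values in every closed \(m\)-invariant set containing \(x\) and \(y\). Moreover, \(f^{w,N}_{yx}(i)=f^{w,N}_{xy}(N-i)\), and \(g\circ f^{w,N}_{xy}=f^{w,N}_{gx\,gy}\) for every isometry \(g\) that preserves \(m\).
\end{Lem}

\begin{proof}
Let \(h\geq1\) and \(f\in\mathcal{G}_N(x,y)\). The functions \(i\mapsto i-h_i\) and \(i\mapsto i+h_i\) are non-decreasing and their mean is \(i\). Hence, by \eqref{eq:mid}, \(T_hf\) satisfies \eqref{eq:discrete}. Since \(h_0=h_N=0\), it follows that \(T_hf\in\mathcal{G}_N(x,y)\). We equip \(\mathcal{G}_N(x,y)\) with the complete metric
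\[
D(f,f')\coloneqq\max_{0<i<N}\frac{d(f(i),f'(i))}{i(N-i)}.
\]
For \(0<i<N\) we have \(h_i\geq1\), and so \eqref{eq:mid} yields
\[
d(T_hf(i),T_hf'(i))\leq D(f,f')\bigl(i(N-i)-h_i^2\bigr)\leq(1-N^{-2})\,D(f,f')\,i(N-i).
\]
Thus \(T_h\) is a strict contraction, and so is \(T_w\). If \(\sigma\) is the bicombing induced by \(m\), then \(i\mapsto\sigma_{xy}(i/N)\) belongs to \(\mathcal{G}_N(x,y)\). Its iterates under \(T_w\) converge to the unique fixed point, and they stay in every closed \(m\)-invariant set containing \(x\) and \(y\). The last two assertions follow from uniqueness.
\end{proof}

For the one-letter word \(w=(1)\) these fixed points are the chains of \cite[Lemma~5.2]{Basso}. We will compare two fixed points by means of a random walk in \(\Z^2\). In what follows, \(\varepsilon_1,\varepsilon_2,\dots\) are independent random signs, uniformly distributed in \(\{-1,1\}\), and \(\Ex\) denotes the expectation.

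\begin{Lem}\label{lem:walk}
Let \(f,f'\colon\{0,\dots,N\}\to X\) and put \(F(i,j)\coloneqq d(f(i),f'(j))\). Let \(v_k=(a_k,b_k)\in\Z^2\) for \(k=1,\dots,r\). Suppose that the closed \(\ell_\infty\)-ball of radius \(\sum_k\norm{v_k}_\infty\) about \(z=(i,j)\in\Z^2\) is contained in \([0,N]^2\). Then
\[
d\bigl(T_{\abs{a_1}}\dotsm T_{\abs{a_r}}f(i),\,T_{\abs{b_1}}\dotsm T_{\abs{b_r}}f'(j)\bigr)\leq\Ex\,F\Bigl(z+\sum_{k=1}^r\varepsilon_kv_k\Bigr).
\]
\end{Lem}

\begin{proof}
By the assumption on \(z\) and the symmetry of \(m\), we have \(T_{\abs{a_1}}f(i)=m(f(i-a_1),f(i+a_1))\) and \(T_{\abs{b_1}}f'(j)=m(f'(j-b_1),f'(j+b_1))\). So for \(r=1\) the assertion is \eqref{eq:mid}. For \(r>1\), apply the case \(r=1\) to the maps \(T_{\abs{a_2}}\dotsm T_{\abs{a_r}}f\) and \(T_{\abs{b_2}}\dotsm T_{\abs{b_r}}f'\), and then use the induction hypothesis at the points \(z\pm v_1\).
\end{proof}

\subsection{Almost scale-invariant words}

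The following lemma is the main ingredient in the proof of Theorem~\ref{thm:ultra}. It provides a single sequence of words for which the random walk of Lemma~\ref{lem:walk} can be steered in any rational direction, up to a small error.

\begin{Lem}\label{lem:words}
There are nonempty words \(w_n\) with integer letters and numbers \(c_n>0\), for \(n\geq1\), with the following property. For all non-zero integers \(p,q\) there is a sequence \(\theta_n\to1\) such that for each \(n\) one can find vectors \(v_k=(a_k,b_k)\in\Z^2\), \(k=1,\dots,r\), satisfying:
\begin{enumerate}
\item deleting the zeros from \((\abs{a_1},\dots,\abs{a_r})\) gives \(w_n^{p^2}\), and deleting the zeros from \((\abs{b_1},\dots,\abs{b_r})\) gives \(w_n^{q^2}\);
\item \(\sum_ka_k^2=c_np^2\), \(\sum_kb_k^2=c_nq^2\) and \(\sum_ka_kb_k=\theta_nc_npq\).
\end{enumerate}
\end{Lem}

\begin{proof}
For a finite set \(H\subset(0,\infty)\) and \(P>0\) we define a word \(w(H,P)\) as follows. Consider all pairs \((jh^2,h)\), where \(h\in H\) and \(j\) is a positive integer with \(jh^2\leq P\). List them in increasing lexicographic order and record their second entries. These words have three properties.
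\begin{enumerate}
\item[(a)] Multiplying every letter of \(w(H,P)\) by \(\lambda>0\) gives \(w(\lambda H,\lambda^2P)\).
\item[(b)] If \(H'\subset H\), then deleting the letters outside \(H'\) from \(w(H,P)\) gives \(w(H',P)\).
\item[(c)] If \(P/h^2\in\Z\) for all \(h\in H\), then \(w(H,lP)=w(H,P)^l\) for all integers \(l\geq1\).
\end{enumerate}
The first two are immediate. For (c), notice that adding \(iP\) to the first entry is an order-preserving bijection from the pairs with first entry in \((0,P]\) to those with first entry in \((iP,(i+1)P]\).

Let \(H_n\) be the set of positive divisors of \((n!)^n\), and put
\[
P_n\coloneqq(n!)^{2n},\qquad w_n\coloneqq w(H_n,P_n),\qquad c_n\coloneqq P_n\cdot\#H_n.
\]
Given \(p\) and \(q\), let \(A\coloneqq\abs{p}^{-1}H_n\) and \(B\coloneqq\abs{q}^{-1}H_n\). Write \(w(A\cup B,P_n)=(u_1,\dots,u_r)\) and define
\[
a_k\coloneqq\begin{cases}pu_k&\text{if }u_k\in A,\\0&\text{otherwise,}\end{cases}
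\qquad
b_k\coloneqq\begin{cases}qu_k&\text{if }u_k\in B,\\0&\text{otherwise.}\end{cases}
\]
By (b) and (a), the non-zero numbers \(\abs{a_k}\) form the word \(w(H_n,p^2P_n)\), which equals \(w_n^{p^2}\) by (c). The same argument applies to the \(b_k\), and so (1) holds.

For every \(u\in A\cup B\) the number \(P_n/u^2\) is an integer, and \(u\) occurs exactly \(P_n/u^2\) times among the \(u_k\). Hence, (2) holds with \(\theta_n\coloneqq\#(A\cap B)/\#H_n\). This is the proportion of those \(h\in H_n\) for which \(\abs{q/p}\,h\in H_n\). Write \(\abs{q/p}=\prod_\pi\pi^{\nu_\pi}\) as a product over finitely many primes \(\pi\). If \(n\) is large, then each of these primes occurs in \((n!)^n\) with an exponent \(e_\pi\geq n\geq\abs{\nu_\pi}\), and therefore
\[
\theta_n=\prod_\pi\Bigl(1-\frac{\abs{\nu_\pi}}{e_\pi+1}\Bigr).
\]
This tends to \(1\) as \(n\to\infty\).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:proper} and~\ref{thm:ultra}}

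Let \(S_n\) be the sum of the letters of \(w_n\) and put \(N_n\coloneqq(n+1)S_n\). To any two bounded sequences \((x_n)\) and \((y_n)\) in \(X\) we associate the map
\begin{equation}\label{eq:limit}
\alpha\colon[0,1]\to X^\omega,\qquad\alpha(t)\coloneqq\bigl[f^{w_n,N_n}_{x_ny_n}(\lfloor tN_n\rfloor)\bigr].
\end{equation}
By \eqref{eq:discrete}, this is a geodesic from \([x_n]\) to \([y_n]\).

\begin{Prop}\label{prop:compatible}
Any two geodesics of the form \eqref{eq:limit} are compatible.
\end{Prop}

\begin{proof}
Let \(\alpha\) and \(\alpha'\) be such geodesics, and let \(f_n\) and \(f_n'\) be the fixed points from which they are obtained. We put \(F(s,t)\coloneqq d(\alpha(s),\alpha'(t))\), and on the grid \(\Lambda_n\coloneqq[0,1]^2\cap N_n^{-1}\Z^2\) we define
\[
F_n(s,t)\coloneqq d\bigl(f_n(sN_n),f_n'(tN_n)\bigr).
\]
The functions \(F\) and \(F_n\) have a common Lipschitz constant, and \(N_n\to\infty\). By considering finite nets in the square, we see that
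\begin{equation}\label{eq:uniform}
\lim_\omega\,\max_{\Lambda_n}\,\abs{F_n-F}=0.
\end{equation}
Since \(F\) is continuous, it suffices to show that it is convex on every compact segment \(J\subset(0,1)^2\) that is parallel to a vector \((p,q)\) with non-zero integer entries. Fix such \(J\), \(p\) and \(q\).

For each \(n\), let \(v_1,\dots,v_r\) be given by Lemma~\ref{lem:words}, and put \(Z_n\coloneqq N_n^{-1}\sum_k\varepsilon_kv_k\). By Lemma~\ref{lem:words}(1),
\[
\norm{Z_n}_\infty\leq\frac{1}{N_n}\sum_k\norm{v_k}_\infty\leq\frac{p^2+q^2}{n+1}\eqqcolon\eta_n.
\]
Furthermore, \(T_{\abs{a_1}}\dotsm T_{\abs{a_r}}\) and \(T_{\abs{b_1}}\dotsm T_{\abs{b_r}}\) are powers of \(T_{w_n}\), so they fix \(f_n\) and \(f_n'\). Hence, Lemma~\ref{lem:walk} shows that
\begin{equation}\label{eq:sub}
F_n(z)\leq\Ex\,F_n(z+Z_n)
\end{equation}
for all \(z\in\Lambda_n\) whose \(\ell_\infty\)-distance to the boundary of the square is at least \(\eta_n\).

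We now use a quadratic test function, as is customary for monotone approximation schemes (compare \cite{BS}). Suppose that \(F\) is not convex on \(J\). After shrinking \(J\), we may assume that there is an affine function \(\ell\) on \(\R^2\) which agrees with \(F\) at the endpoints of \(J\) and satisfies \(\ell(z_\ast)<F(z_\ast)\) for some \(z_\ast\in J\). Choose affine coordinates \((\lambda,\mu)\) on \(\R^2\) such that \(J=\{0\leq\lambda\leq1,\ \mu=0\}\), and let
\[
\phi\coloneqq\ell+\kappa\lambda(1-\lambda)+K\mu^2,
\]
where the constants are chosen as follows. First take \(\kappa>0\) so small that \(F-\ell-\kappa\lambda(1-\lambda)\) has a positive value \(2c\) at \(z_\ast\). Next take \(\varrho>0\) so small that the parallelogram \(R\coloneqq\{0\leq\lambda\leq1,\ \abs{\mu}\leq\varrho\}\) lies in \((0,1)^2\) and \(F-\ell\leq c\) on its sides \(\lambda=0\) and \(\lambda=1\). Finally take \(K>0\) so large that \(F-\phi\leq c\) on the other two sides. Then \(F-\phi\leq c\) on \(\partial R\), whereas \((F-\phi)(z_\ast)=2c\).

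For large \(n\), let \(z_n\) be a point at which \(F_n-\phi\) attains its maximum over \(\Lambda_n\cap R\). By \eqref{eq:uniform} and the continuity of \(F-\phi\), there is \(\eta>0\) such that for \(\omega\)-almost all \(n\) the \(\ell_\infty\)-distance from \(z_n\) to \(\partial R\) exceeds \(\eta\). If in addition \(\eta_n<\eta\), then \eqref{eq:sub} applies to \(z_n\), and \(z_n+Z_n\) takes values in \(\Lambda_n\cap R\). Consequently, for \(\omega\)-almost all \(n\),
\begin{equation}\label{eq:nonneg}
0\leq\Ex\,F_n(z_n+Z_n)-F_n(z_n)\leq\Ex\,\phi(z_n+Z_n)-\phi(z_n).
\end{equation}
Let \(\Phi(s,t)=\phi_{11}s^2+\phi_{12}st+\phi_{22}t^2\) be the homogeneous quadratic part of the polynomial \(\phi\). As \(\mu\) is constant along \(J\) and \(\lambda\) is not, we have \(\Phi(p,q)<0\). Since the signs \(\varepsilon_k\) are independent and centred, Lemma~\ref{lem:words}(2) shows that the right-hand side of \eqref{eq:nonneg} equals
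\[
\Ex\,\Phi(Z_n)=\frac{1}{N_n^2}\sum_k\Phi(v_k)=\frac{c_n}{N_n^2}\Bigl(\Phi(p,q)-(1-\theta_n)\,\phi_{12}\,pq\Bigr).
\]
This is negative for all large \(n\), because \(\theta_n\to1\). We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ultra}]
Let \(m\) be the conical midpoint map of Lemma~\ref{lem:mid}, and let \(\Gamma\) be the family of all geodesics \eqref{eq:limit}. By Proposition~\ref{prop:compatible} and Lemma~\ref{lem:family}, \(\Gamma\) defines a reversible consistent convex bicombing \(\gamma\) on \(X^\omega\), and \(\gamma_{xy}\) is given by \eqref{eq:limit} for any sequences representing \(x\) and \(y\). If \(C\subset X\) is closed and \(\sigma\)-convex, then it is \(m\)-invariant. Representing \(x,y\in C^\omega\) by sequences in \(C\), we infer from Lemma~\ref{lem:fixed} that \(\gamma_{xy}\) lies in \(C^\omega\). If \(\sigma\) is \(G\)-equivariant, then so is \(m\), and by Lemma~\ref{lem:fixed} so is \(\gamma\).
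\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
A proper space \(X\) is complete and \(C^\omega=C\) for every closed set \(C\subset X\), including \(C=X\). So the result is a special case of Theorem~\ref{thm:ultra}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let \(X\) be the injective space on which \(G\) acts. It is complete and has a \(G\)-equivariant conical bicombing by \cite[Proposition~3.8]{Lang}. Theorem~\ref{thm:ultra} provides the desired bicombing on \(X^\omega\). The action on \(X^\omega\) is metrically proper, since this can be tested at a point \(o\in X\). Choose \(r>0\) such that every point of \(X\) is at distance less than \(r\) from \(Go\). Given \([x_n]\in X^\omega\), pick \(g_n\in G\) with \(d(x_n,g_no)\leq r\). As \((x_n)\) is bounded, the \(g_n\) take only finitely many values. Hence, there is \(g\in G\) with \(g_n=g\) for \(\omega\)-almost all \(n\), and so \(d([x_n],go)\leq r\).
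\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Consistent bicombings on injective spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Admissible sets}

In this section \(X\) is an injective metric space. By a theorem of Aronszajn and Panitchpakdi \cite{AP}, \(X\) is hyperconvex: every family of closed balls \(B(z_i,r_i)\) with \(d(z_i,z_j)\leq r_i+r_j\) for all \(i,j\) has a common point. A nonempty intersection of closed balls is called an \textit{admissible} set. The following facts are standard.

\begin{Lem}\label{lem:admissible}
Let \(x\in X\). If \(A\subset X\) is admissible, then the distance \(d(x,A)\) is attained. If \((A_k)\) is a family of pairwise intersecting admissible sets, then \(\bigcap_kA_k\) is admissible and
\[
d\Bigl(x,\bigcap_kA_k\Bigr)=\sup_k\,d(x,A_k).
\]
\end{Lem}

\begin{proof}
Write \(A=\bigcap_iB(z_i,r_i)\) and put \(r\coloneqq\max\{0,\sup_i(d(x,z_i)-r_i)\}\). The triangle inequality gives \(r\leq d(x,A)\), and by hyperconvexity \(B(x,r)\) meets \(A\). Thus \(d(x,A)=r\), and this distance is attained. The balls that define the sets \(A_k\) intersect pairwise, so they have a common point. The last assertion now follows from the formula for \(d(x,A)\).
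\end{proof}

\subsection{Adding one geodesic}

The heart of the proof of Theorem~\ref{thm:injective} is the following extension step.

\begin{Prop}\label{prop:add}
Let \(\Gamma\) be a family of pairwise compatible geodesics in \(X\) that contains all constant geodesics. Then for all \(x,y\in X\) there is a geodesic from \(x\) to \(y\) which is compatible with every member of \(\Gamma\).
\end{Prop}

\begin{proof}
Notice that all members of \(\Gamma\) are straight. Put \(L\coloneqq d(x,y)\) and \(I_s\coloneqq B(x,sL)\cap B(y,(1-s)L)\). By a \textit{tube} we mean a family \((A_s)_{s\in[0,1]}\) of admissible sets \(A_s\subset I_s\) such that
\[
(s,t)\mapsto d(\beta(t),A_s)
\]
is convex on \([0,1]^2\) for every \(\beta\in\Gamma\). By Lemma~\ref{lem:admissible},
\[
d(\beta(t),I_s)=\max\bigl\{0,\ d(\beta(t),x)-sL,\ d(\beta(t),y)-(1-s)L\bigr\},
\]
and so \((I_s)\) is a tube. We order tubes by termwise inclusion. By Lemma~\ref{lem:admissible} again, the termwise intersection of a chain of tubes is a tube. Hence, by Zorn's lemma there is a minimal tube \((A_s)\). We will show in two steps that each \(A_s\) is a singleton.

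First, we claim that for every \(\beta\in\Gamma\) the function
\[
R_\beta(s,t)\coloneqq\sup_{u\in A_s}d(\beta(t),u)
\]
is convex on \([0,1]^2\). It is convex in \(t\) for fixed \(s\), since \(\beta\) is straight. So consider two points \((a,t_a)\) and \((b,t_b)\) of the square with \(a<b\). Let \(\vartheta\) and \(\ell\) be the affine functions on \([a,b]\) with \(\vartheta(s)=t_s\) and \(\ell(s)=R_\beta(s,t_s)\) for \(s\in\{a,b\}\). We have to show that \(A_s\subset B(\beta(\vartheta(s)),\ell(s))\) for all \(s\in[a,b]\). By minimality, it suffices to prove that
\[
A_s'\coloneqq\begin{cases}A_s\cap B\bigl(\beta(\vartheta(s)),\ell(s)\bigr)&\text{if }s\in[a,b],\\A_s&\text{otherwise}\end{cases}
\]
defines a tube. The convex function \(s\mapsto d(\beta(\vartheta(s)),A_s)\) is bounded above by \(\ell\) at \(a\) and \(b\), and hence on \([a,b]\). So each \(A_s'\) is nonempty by Lemma~\ref{lem:admissible}. Let \(\beta'\in\Gamma\) and put
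\[
\phi(s,t)\coloneqq d(\beta'(t),A_s),\qquad\psi(s,t)\coloneqq d\bigl(\beta'(t),\beta(\vartheta(s))\bigr)-\ell(s).
\]
The function \(\phi\) is convex on the square. As \(\beta\) and \(\beta'\) are compatible, \(\psi\) is convex on the strip \(S\coloneqq[a,b]\times[0,1]\). By Lemma~\ref{lem:admissible}, the function \(\chi(s,t)\coloneqq d(\beta'(t),A_s')\) equals \(\max\{\phi,\psi\}\) on \(S\) and \(\phi\) outside \(S\). Since \(A_a'=A_a\) and \(A_b'=A_b\), we have \(\psi\leq\phi\) on \(\{a,b\}\times[0,1]\). Now let \(J\) be a compact segment in the square and let \(\ell'\) be the affine function on \(J\) that agrees with \(\chi\) at the endpoints. Since \(\phi\leq\chi\), we get \(\phi\leq\ell'\) on \(J\). Each endpoint of \(J\cap S\) is an endpoint of \(J\) or lies in \(\{a,b\}\times[0,1]\), and in both cases \(\psi\leq\ell'\) at that point. Hence \(\psi\leq\ell'\) on \(J\cap S\), and so \(\chi\leq\ell'\) on \(J\). Thus \(\chi\) is convex and \((A_s')\) is a tube. This proves the claim.

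Second, let \(r\coloneqq\frac12\sup_s\diam A_s\), which is finite, and put
\[
A_s''\coloneqq A_s\cap\bigcap_{u\in A_s}B(u,r).
\]
The sets on the right-hand side intersect pairwise. By Lemma~\ref{lem:admissible}, \(A_s''\) is admissible and
\[
d(\beta(t),A_s'')=\max\bigl\{d(\beta(t),A_s),\ R_\beta(s,t)-r\bigr\}
\]
for all \(\beta\in\Gamma\). In view of the claim, \((A_s'')\) is a tube, and so \(A_s''=A_s\) for all \(s\). But \(\diam A_s''\leq r\). It follows that \(2r\leq r\), that is, \(r=0\).

Thus, \(A_s=\{\alpha(s)\}\) for a map \(\alpha\colon[0,1]\to X\) with \(\alpha(0)=x\) and \(\alpha(1)=y\). By the definition of a tube, \(\alpha\) is compatible with every member of \(\Gamma\). In particular, it is compatible with all constant maps, and therefore it is a geodesic.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:injective} and Corollary~\ref{cor:hull}}

Both results now follow quickly.

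\begin{proof}[Proof of Theorem~\ref{thm:injective}]
The members of \(\Gamma\) together with the constant geodesics are pairwise compatible. By Zorn's lemma, they belong to a maximal family of pairwise compatible geodesics. By Proposition~\ref{prop:add}, this family contains a geodesic from \(x\) to \(y\) for all \(x,y\in X\). Lemma~\ref{lem:family} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hull}]
Here \(X\) is an arbitrary metric space. By Lemma~\ref{lem:family}, the geodesics of the given bicombing are pairwise compatible and straight in \(X\). Since a supremum of convex functions is convex, \eqref{eq:extremal} shows that they are also straight in \(E(X)\); this is \cite[Lemma~3.1]{DL}. Now apply Theorem~\ref{thm:injective} to \(E(X)\). The second assertion follows, since a bicombing \(\gamma\) can be restricted to any \(\gamma\)-convex set.
\end{proof}

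%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constructing counterexamples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{An obstruction}

We first look for spaces in which every geodesic between two given points leaves some closed convex set and later returns to it. The following definition isolates a mechanism that produces this behaviour.

\begin{Def}
Let \(Y\) be a separable complete metric space of diameter \(1\) with a reversible conical bicombing \(\sigma\). We say that \((Y,\sigma)\) is \textit{obstructed} if there are points \(o_0,o_1\in Y\), a \(1\)-Lipschitz function \(\tau\colon Y\to[0,1]\) and continuous functions \(Q_\delta\colon Y\to\R\), for \(\delta>0\), such that:
\begin{enumerate}
\item[(O1)] \(\tau(o_0)=0\), \(\tau(o_1)=1\) and \(Q_\delta(o_0)=Q_\delta(o_1)=0\);
\item[(O2)] \(\tau\circ\sigma_{uv}\) is affine for all \(u,v\in Y\), and \(Q_\delta\circ\sigma_{uv}\) is affine whenever \(\abs{\tau(u)-\tau(v)}\leq\delta\);
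\item[(O3)] \(\lim_{\delta\to0}Q_\delta(u)=\tau(u)(1-\tau(u))\) for all \(u\in Y\).
\end{enumerate}
\end{Def}

\begin{Lem}\label{lem:obstruction}
If \((Y,\sigma)\) is obstructed, then there is a countable family \(\mathcal{C}\) of nonempty closed \(\sigma\)-convex subsets of \(Y\) with the following property. For every geodesic \(\alpha\) from \(o_0\) to \(o_1\) there are \(C\in\mathcal{C}\) and \(a<t<b\) such that \(\alpha(a),\alpha(b)\in C\) and \(\alpha(t)\notin C\).
\end{Lem}

\begin{proof}
Let \(\mathcal{C}\) consist of all nonempty sets of the form
\[
C(\delta,I,\ell)\coloneqq\bigl\{u\in Y:\tau(u)\in I,\ Q_\delta(u)\leq\ell(\tau(u))\bigr\},
\]
where \(\delta>0\) is rational, \(I\subset[0,1]\) is a closed interval with rational endpoints and of length at most \(\delta\), and \(\ell\) is an affine function with rational coefficients. These sets are closed, and they are \(\sigma\)-convex by (O2).

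Let \(\alpha\) be a geodesic from \(o_0\) to \(o_1\). The function \(\tau\circ\alpha\) is \(1\)-Lipschitz, so (O1) forces \(\tau(\alpha(t))=t\) for all \(t\). By (O3), there is a rational \(\delta>0\) such that \(q\coloneqq Q_\delta\circ\alpha\) satisfies \(q(\frac12)>0\). As \(q(0)=q(1)=0\), the continuous function \(q\) is not convex. Convexity is a local property, so \(q\) is not convex on some interval \(I\) as above. Hence, there are \(a<t<b\) in \(I\) and an affine function \(\ell\) with rational coefficients such that \(q(a)<\ell(a)\), \(q(b)<\ell(b)\) and \(q(t)>\ell(t)\). The set \(C(\delta,I,\ell)\) has the desired property.
\end{proof}

We will also use the following immediate consequence of \eqref{eq:conical}. If \(C\) is nonempty and \(\sigma\)-convex, then
\begin{equation}\label{eq:dist}
d(\sigma_{uv}(t),C)\leq(1-t)\,d(u,C)+t\,d(v,C)
\end{equation}
for all \(u,v\in Y\) and \(t\in[0,1]\).

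\subsection{Two obstructed spaces}

We recall the space of Basso, Krifka and Soultanis on two generators. Let \(V\) be the countable set generated from two symbols \(o_0,o_1\) by the operation
\[
m(u,v)\coloneqq\begin{cases}\{u,v\}&\text{if }u\neq v,\\u&\text{if }u=v.\end{cases}
\]
The \textit{depth} of \(o_0\) and \(o_1\) is zero, and that of \(\{u,v\}\) exceeds the larger of the depths of \(u\) and \(v\) by one. A \textit{splitting} of \(u\in V\) is an ordered pair \((u_0,u_1)\) with \(m(u_0,u_1)=u\), and the splitting \((u,u)\) is called \textit{trivial}. Let \(d\) be the discrete metric on \(\{o_0,o_1\}\). For all other pairs \(u,v\in V\) define, by recursion on the sum of the depths,
\begin{equation}\label{eq:BKS}
d(u,v)\coloneqq\min\bigl[\tfrac12d(u_0,v_0)+\tfrac12d(u_1,v_1)\bigr],
\end{equation}
where the minimum is taken over all splittings \((u_0,u_1)\) of \(u\) and \((v_0,v_1)\) of \(v\) that are not both trivial. It is proved in \cite[Section~3]{BKS} that \(d\) is a metric on \(V\). By \eqref{eq:BKS}, \(V\) has diameter \(1\) and \(m\) is a conical midpoint map. Let \(Y\) be the completion of \(V\). Then \(m\) extends to a conical midpoint map on \(Y\), and we denote the induced bicombing by \(\sigma\).

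For \(\delta\geq0\) and \(r\in\R\) put \(\psi_\delta(r)\coloneqq\max\{\abs{r}-\delta,0\}^2\). We define \(\tau\) and \(Q_\delta\) on \(V\) by (O1) and the recursions
\begin{equation}\label{eq:recursion}
\begin{split}
\tau(m(u,v))&=\tfrac12\tau(u)+\tfrac12\tau(v),\\
Q_\delta(m(u,v))&=\tfrac12Q_\delta(u)+\tfrac12Q_\delta(v)+\tfrac14\psi_\delta\bigl(\tau(v)-\tau(u)\bigr),
\end{split}
\end{equation}
which hold trivially when \(u=v\). If one splits \(u\) repeatedly and follows a random branch, then the values of \(\tau\) form a martingale. The number \(Q_\delta(u)\) is its expected quadratic variation after every jump has been shortened by \(\delta/2\).

\begin{Lem}\label{lem:Y}
The functions \(\tau\) and \(Q_\delta\) extend continuously to \(Y\). The extensions take values in \([0,1]\), and they satisfy \eqref{eq:recursion} and
\begin{equation}\label{eq:holder}
\abs{Q_\delta(u)-Q_\delta(v)}\leq2\sqrt{d(u,v)}
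\end{equation}
for all \(u,v\in Y\) and \(\delta\geq0\). With these functions, \((Y,\sigma)\) is obstructed.
\end{Lem}

\begin{proof}
By \eqref{eq:BKS} and induction, \(\tau\colon V\to[0,1]\) is \(1\)-Lipschitz. We claim that
\begin{equation}\label{eq:Delta}
\Delta(u,v)\coloneqq\Bigl(\sqrt{Q_\delta(u)}-\sqrt{Q_\delta(v)}\Bigr)^2+\bigl(\tau(u)-\tau(v)\bigr)^2\leq d(u,v)
\end{equation}
for all \(u,v\in V\). This is clear if \(u,v\in\{o_0,o_1\}\). Otherwise, choose splittings that attain the minimum in \eqref{eq:BKS}, and put \(r\coloneqq\tau(u_1)-\tau(u_0)\) and \(r'\coloneqq\tau(v_1)-\tau(v_0)\). By \eqref{eq:recursion}, \(\sqrt{Q_\delta(u)}\) is the Euclidean norm of the vector
\[
\Bigl(\sqrt{Q_\delta(u_0)/2},\ \sqrt{Q_\delta(u_1)/2},\ \tfrac12\sqrt{\psi_\delta(r)}\Bigr),
\]
and similarly for \(v\). Since \(\sqrt{\psi_\delta}\) is \(1\)-Lipschitz, the triangle inequality in \(\R^3\) gives
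\[
\Bigl(\sqrt{Q_\delta(u)}-\sqrt{Q_\delta(v)}\Bigr)^2\leq\frac12\sum_{i=0}^1\Bigl(\sqrt{Q_\delta(u_i)}-\sqrt{Q_\delta(v_i)}\Bigr)^2+\frac{(r-r')^2}{4}.
\]
On the other hand,
\[
\bigl(\tau(u)-\tau(v)\bigr)^2=\frac12\sum_{i=0}^1\bigl(\tau(u_i)-\tau(v_i)\bigr)^2-\frac{(r-r')^2}{4}.
\]
Adding these relations, we obtain \(\Delta(u,v)\leq\frac12\Delta(u_0,v_0)+\frac12\Delta(u_1,v_1)\), and \eqref{eq:Delta} follows by induction.

Taking \(v=o_0\) in \eqref{eq:Delta} shows that \(Q_\delta\leq1\), and then \eqref{eq:Delta} implies \eqref{eq:holder} on \(V\). Hence, \(\tau\) and \(Q_\delta\) extend to \(Y\), and \eqref{eq:recursion} and \eqref{eq:holder} remain valid. Property (O2) follows from \eqref{eq:recursion} by induction over the dyadic times and continuity, since \(\psi_\delta\) vanishes on \([-\delta,\delta]\). Finally, induction on the depth shows that \(\lim_{\delta\to0}Q_\delta(u)=Q_0(u)=\tau(u)(1-\tau(u))\) for all \(u\in V\). As the bound \eqref{eq:holder} does not depend on \(\delta\), (O3) holds on all of \(Y\).
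\end{proof}

For the second part of Theorem~\ref{thm:counter} we need an obstructed space whose bicombing is convex. We find it inside \(Y^\omega\), by averaging with a single step size.

\begin{Lem}\label{lem:Yprime}
There is an obstructed pair \((Y',\sigma')\) such that \(\sigma'\) is convex.
\end{Lem}

\begin{proof}
Let \(u=[u_n]\) and \(v=[v_n]\) be points of \(Y^\omega\). For \(n\geq2\) let \(f_n\in\mathcal{G}_n(u_n,v_n)\) be the fixed point of \(T_1\) given by Lemma~\ref{lem:fixed}, so that
\begin{equation}\label{eq:chain}
f_n(i)=m\bigl(f_n(i-1),f_n(i+1)\bigr)\qquad(0<i<n).
\end{equation}
Then \(\sigma'_{uv}(t)\coloneqq[f_n(\lfloor tn\rfloor)]\) is a geodesic from \(u\) to \(v\). If \((f_n')\) is a second sequence of this kind, then \(i\mapsto d(f_n(i),f_n'(i))\) is a convex sequence by \eqref{eq:mid} and \eqref{eq:chain}. Hence, the distance between the two limit geodesics is a convex function of \(t\). It follows that \(\sigma'_{uv}\) does not depend on the representatives of \(u\) and \(v\), and that \(\sigma'\) is a convex bicombing on \(Y^\omega\). It is reversible by Lemma~\ref{lem:fixed}.

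We define
\[
\tau'(u)\coloneqq\lim_\omega\tau(u_n),\qquad Q_\delta'(u)\coloneqq\lim_\omega Q_{2\delta/n}(u_n).
\]
By Lemma~\ref{lem:Y}, these functions are well-defined and satisfy (O1), \(\tau'\) is \(1\)-Lipschitz, and \(Q'_\delta\) satisfies \eqref{eq:holder}. Put \(r_n\coloneqq\tau(v_n)-\tau(u_n)\) and \(q_n(i)\coloneqq Q_{2\delta/n}(f_n(i))\). By \eqref{eq:recursion} and \eqref{eq:chain}, we have \(\tau(f_n(i))=\tau(u_n)+ir_n/n\) and
\[
q_n(i)-\tfrac12q_n(i-1)-\tfrac12q_n(i+1)=\tfrac14\psi_{2\delta/n}(2r_n/n)=n^{-2}\psi_\delta(r_n)
\]
for \(0<i<n\). Therefore,
\[
q_n(i)=\bigl(1-\tfrac in\bigr)q_n(0)+\tfrac in\,q_n(n)+\tfrac in\bigl(1-\tfrac in\bigr)\psi_\delta(r_n).
\]
In the limit we find that \(\tau'\circ\sigma'_{uv}\) is affine and
\begin{equation}\label{eq:Qprime}
Q_\delta'(\sigma'_{uv}(t))=(1-t)\,Q_\delta'(u)+t\,Q_\delta'(v)+t(1-t)\,\psi_\delta\bigl(\tau'(v)-\tau'(u)\bigr).
\end{equation}
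In particular, (O2) holds.

Let \(Y'\subset Y^\omega\) be the closure of the countable set generated from \(o_0\) and \(o_1\) by the operations \((u,v)\mapsto\sigma'_{uv}(t)\) with \(t\) rational. Then \(Y'\) is separable, complete, \(\sigma'\)-convex and of diameter \(1\). It remains to check (O3) on \(Y'\). The set of all \(u\in Y^\omega\) with \(\lim_{\delta\to0}Q_\delta'(u)=\tau'(u)(1-\tau'(u))\) contains \(o_0\) and \(o_1\), and it is closed by \eqref{eq:holder}. It is \(\sigma'\)-convex by \eqref{eq:Qprime} and the identity
\[
(1-t)\,a(1-a)+t\,b(1-b)+t(1-t)(b-a)^2=c(1-c),
\]
where \(c=(1-t)a+tb\). Hence, it contains \(Y'\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

It remains to enlarge \(Y\) and \(Y'\) in such a way that the relevant geodesics are forced to respect the sets of Lemma~\ref{lem:obstruction}. We equip all products with the sum of the metrics of their two factors. By the triangle inequality, in any subset of such a product the following holds:
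\begin{enumerate}
\item[(\(\ast\))] if the endpoints of a geodesic have the same second coordinate, then the second coordinate is constant along the geodesic.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(1)]
Let \((Y,\sigma)\) be as in Lemma~\ref{lem:Y} and let \(\mathcal{C}\) be the family given by Lemma~\ref{lem:obstruction}. For each \(C\in\mathcal{C}\) we add a new point \(z_C\) to \(Y\), and we put
\[
d(z_C,u)\coloneqq1+d(u,C),\qquad d(z_C,z_{C'})\coloneqq2
\]
for \(u\in Y\) and \(C'\neq C\). Since \(\diam Y=1\), this defines a separable metric space \(B\supset Y\) of diameter at most \(2\). By \eqref{eq:mid} and \eqref{eq:dist}, the inequality
\begin{equation}\label{eq:doss}
d(e,m(u,v))\leq\tfrac12d(e,u)+\tfrac12d(e,v)\qquad(u,v\in Y)
\end{equation}
holds for all \(e\in B\). By \eqref{eq:extremal}, it then holds for all \(e\in E(B)\), and \(E(B)\) is bounded.

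Next, we extend \(m\) to \(E(B)\) by the method of \cite[Section~3]{Basso}. Equip the set of unordered pairs of (possibly equal) points of \(E(B)\) with the \(1\)-Wasserstein metric
\[
W\bigl(\{e_0,e_1\},\{e_0',e_1'\}\bigr)\coloneqq\tfrac12\min\bigl\{d(e_0,e_0')+d(e_1,e_1'),\ d(e_0,e_1')+d(e_1,e_0')\bigr\}.
\]
Consider the partially defined map that sends \(\{u,v\}\) to \(m(u,v)\) for \(u,v\in Y\), and \(\{e,e\}\) to \(e\) for \(e\in E(B)\). It is \(1\)-Lipschitz by \eqref{eq:mid} and \eqref{eq:doss}. As \(E(B)\) is injective, it has a \(1\)-Lipschitz extension to all pairs. This is a conical midpoint map \(M\) on \(E(B)\) which extends \(m\). Let \(Z\) be the closure of the set generated by \(M\) from a countable dense subset of \(B\). Then \(Z\) is bounded, separable, complete and \(M\)-invariant, and it contains \(B\). We define
\[
X_1\coloneqq\bigl\{(e,\lambda)\in Z\times[0,1]:d(e,Y)\leq\lambda\bigr\}.
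\]
This space is bounded, separable and complete. Since \(Y\) is \(M\)-invariant, we have \(d(M(e,e'),Y)\leq\frac12d(e,Y)+\frac12d(e',Y)\). Hence,
\[
\bigl((e,\lambda),(e',\lambda')\bigr)\mapsto\bigl(M(e,e'),\tfrac12(\lambda+\lambda')\bigr)
\]
is a conical midpoint map on \(X_1\), and it induces a reversible conical bicombing.

By (\(\ast\)), every geodesic in \(X_1\) from \((o_0,0)\) to \((o_1,0)\) has the form \(t\mapsto(\alpha(t),0)\) for a geodesic \(\alpha\) in \(Y\). For each \(C\in\mathcal{C}\) the point \((z_C,1)\) belongs to \(X_1\), and its distance to \((\alpha(t),0)\) equals \(2+d(\alpha(t),C)\). By Lemma~\ref{lem:obstruction}, for some \(C\) this is not a convex function of \(t\). So no geodesic from \((o_0,0)\) to \((o_1,0)\) is straight. As all geodesics of a convex bicombing are straight, \(X_1\) admits no convex bicombing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(2)]
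Let \((Y',\sigma')\) be as in Lemma~\ref{lem:Yprime} and let \(\mathcal{C}\) be the corresponding family from Lemma~\ref{lem:obstruction}. Choose a sequence \((C_j)_{j\geq1}\) in \(\mathcal{C}\) in which every member of \(\mathcal{C}\) occurs infinitely often, and put
\[
X_2\coloneqq\bigl\{(u,\lambda)\in Y'\times\ell_1:0\leq\lambda_j\leq2^{-j}\bigl(1-d(u,C_j)\bigr)\text{ for all }j\geq1\bigr\}.
\]
This space is bounded, separable and complete, and it contains \(Y'\times\{0\}\). The product of \(\sigma'\) with the linear bicombing of \(\ell_1\) is a reversible convex bicombing on \(Y'\times\ell_1\). By \eqref{eq:dist}, it restricts to \(X_2\).

Now let \(\gamma\) be any conical bicombing on \(X_2\). We claim that \(C\times\{0\}\) is \(\gamma\)-convex for every \(C\in\mathcal{C}\). Let \(u,v\in C\) and \(t\in[0,1]\). By (\(\ast\)), we have \(\gamma((u,0),(v,0),t)=(y,0)\) for some \(y\in Y'\). Choose \(j\) with \(C_j=C\), and let \(\xi\in\ell_1\) be \(2^{-j}\) times the \(j\)th unit vector. A point \((y',\xi)\) lies in \(X_2\) if and only if \(y'\in C\). Hence, by (\(\ast\)), we have \(\gamma((u,\xi),(v,\xi),t)=(y',\xi)\) for some \(y'\in C\), and \eqref{eq:conical} gives \(d(y,y')\leq2^{-j}\). Since \(j\) can be taken arbitrarily large and \(C\) is closed, it follows that \(y\in C\), as claimed.

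By (\(\ast\)), the \(\gamma\)-geodesic from \((o_0,0)\) to \((o_1,0)\) has the form \(t\mapsto(\alpha(t),0)\) for a geodesic \(\alpha\) in \(Y'\). Let \(C\in\mathcal{C}\) and \(a<t<b\) be as in Lemma~\ref{lem:obstruction}. By the claim, the \(\gamma\)-geodesic from \((\alpha(a),0)\) to \((\alpha(b),0)\) stays in \(C\times\{0\}\), and so it does not pass through \((\alpha(t),0)\). Therefore, \(\gamma\) is not consistent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP}
N.~Aronszajn and P.~Panitchpakdi,
\textit{Extension of uniformly continuous transformations and hyperconvex metric spaces},
Pacific J. Math. \textbf{6} (1956), 405--439.

\bibitem{Baillon}
J.-B.~Baillon,
\textit{Nonexpansive mapping and hyperconvex spaces},
Contemp. Math. \textbf{72} (1988), 11--19.

\bibitem{BS}
G.~Barles and P.~E.~Souganidis,
\textit{Convergence of approximation schemes for fully nonlinear second order equations},
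Asymptotic Anal. \textbf{4} (1991), 271--283.

\bibitem{Basso}
G.~Basso,
\textit{Extending and improving conical bicombings},
Enseign. Math. (2) \textbf{70} (2024), 165--196; arXiv:2005.13941.

\bibitem{BKS}
G.~Basso, Y.~Krifka and E.~Soultanis,
\textit{A non-compact convex hull in generalized non-positive curvature},
Math. Ann. \textbf{390} (2024); arXiv:2301.03835.

\bibitem{BM}
G.~Basso and B.~Miesch,
\textit{Conical geodesic bicombings on subsets of normed vector spaces},
Adv. Geom. \textbf{19} (2019), 151--164; arXiv:1604.04163.

\bibitem{BH}
M.~R.~Bridson and A.~Haefliger,
\textit{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss. 319, Springer, Berlin, 1999.

\bibitem{DL}
D.~Descombes and U.~Lang,
\textit{Convex geodesic bicombings and hyperbolicity},
Geom. Dedicata \textbf{177} (2015), 367--384.

\bibitem{HHP}
T.~Haettel, N.~Hoda and H.~Petyt,
\textit{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity},
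Geom. Topol. \textbf{27} (2023), 1587--1633.

\bibitem{Isbell}
J.~R.~Isbell,
\textit{Six theorems about injective metric spaces},
Comment. Math. Helv. \textbf{39} (1964), 65--76.

\bibitem{Lang}
U.~Lang,
\textit{Injective hulls of certain discrete metric spaces and groups},
J. Topol. Anal. \textbf{5} (2013), 297--331.

\bibitem{Sine}
R.~Sine,
\textit{On nonlinear contraction semigroups in sup norm spaces},
Nonlinear Anal. \textbf{3} (1979), 885--890.

\bibitem{Soardi}
P.~M.~Soardi,
\textit{Existence of fixed points of nonexpansive mappings in certain Banach lattices},
Proc. Amer. Math. Soc. \textbf{73} (1979), 25--29.

\end{thebibliography}

\end{document}
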